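# Global Controllability of a Fluid-Structure Interaction System Governed by the Navier–Stokes and Damped Plate Equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a viscous incompressible fluid in a periodic channel of dimension two or three, whose moving upper wall is a damped beam or plate. We prove that this free-boundary system is globally exactly controllable to trajectories in any positive time, by a force acting on an arbitrarily small part of the fluid. In particular, it is globally null-controllable. The initial data are arbitrarily large, the damping parameter is any positive number, and no control acts on the structure. The controlled solution is strong, and the plate never touches the bottom. The main tool is a result on the Navier–Stokes equations alone, which moves a force from one ball to a neighbouring one without creating a boundary layer.

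## 1 Introduction and main results

A standard model for blood flow in large vessels couples the Navier–Stokes equations with a damped beam or plate equation for the wall. Its controllability has been established near the rest state, in dimension two, by Buffe and Takahashi [7, 8]. Badra, Dardé and Zongo [4] allow any damping parameter, for a linear model in which the heat equation replaces the fluid and both equations are controlled. Here we return to the nonlinear model and remove the smallness assumption on the data.

Let $d\in\{2,3\}$, $\mathcal I=(\mathbb R/2\pi\mathbb Z)^{d-1}$ and $x=(x',x_d)$. Primes denote derivatives in $x'$, and $\dot H^s$ is the space of functions in $H^s(\mathcal I)$ with zero mean. For $\eta>-1$, set
$$\Omega_\eta=\{x\in\mathcal I\times\mathbb R:\ 0<x_d<1+\eta(x')\},\qquad \Omega=\Omega_0,\qquad N_\eta=(-\nabla'\eta,1).$$
Given a viscosity $\nu>0$ and a damping parameter $\alpha>0$, we study
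$$
\begin{cases}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p=f,\quad \operatorname{div}u=0&\text{in }\Omega_{\eta(t)},\\
u=0&\text{on }\{x_d=0\},\\
u=\partial_t\eta\,e_d&\text{on }\{x_d=1+\eta\},\\
\partial_t^2\eta+\Delta'^2\eta-\alpha\Delta'\partial_t\eta=-e_d\cdot\mathbb T(u,p)N_\eta|_{x_d=1+\eta}&\text{in }\mathcal I,
\end{cases}\tag{1.1}
$$
where $\mathbb T(u,p)=2\nu Du-pI$ and $Du$ is the symmetric gradient.

The state is $Z=(u,\eta,\xi)$ with $\xi=\partial_t\eta$. The state space $\mathcal Z$ is defined by
$$\eta\in\dot H^3,\quad\eta>-1,\quad\xi\in\dot H^1,\quad u\in H^1(\Omega_\eta),\quad\operatorname{div}u=0,\quad u|_{x_d=0}=0,\quad u|_{x_d=1+\eta}=\xi e_d .$$
Extending $u$ by $\xi e_d$ above the plate, we set
$$\operatorname{dist}(Z,\tilde Z)=\|e^{-x_d}(u-\tilde u)\|_{H^1(\mathcal I\times(0,\infty))}+\|\eta-\tilde\eta\|_{H^3}+\|\xi-\tilde\xi\|_{H^1}.$$
A solution of (1.1) on $[0,T]$ is *strong* if $Z\in C([0,T];\mathcal Z)$, if $\eta\in L^2(0,T;H^4)\cap H^2(0,T;L^2)$, and if $\partial_tu,\nabla^2u,p,\nabla p,f$ are square integrable in space and time. This excludes contact with the bottom.

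### 1.1 Control problem

**Definition 1.1.** A strong solution is *controlled from* an open set $\omega$ if its force is supported in $[0,T]\times K$, where $K\subset\omega$ is compact and $K\subset\Omega_{\eta(t)}$ for all $t$.

Such a solution is determined by its initial state and its force (Section 2.3). Our main result is the following.

**Theorem 1.2.** *Let $d\in\{2,3\}$ and $\nu,\alpha,T>0$. Let $Z_0=(u_0,\eta_0,\xi_0)\in\mathcal Z$, and let $\bar Z=(\bar u,\bar\eta,\bar\xi)$ be a strong solution of (1.1) on $[0,T]$ with $f=0$. Let $\omega$ be an open set that meets $\Omega_{\eta_0}\cap\Omega_{\bar\eta(T)}$. Then there is a strong solution $Z$, controlled from $\omega$, such that*
$$Z(0)=Z_0,\qquad Z(T)=\bar Z(T).$$
*In particular, taking $\bar Z=0$, system (1.1) is globally null-controllable in any time.*

**Remark 1.3.** A set $\omega=\omega'\times(0,\delta)$, with $\omega'\subset\mathcal I$ open and non-empty, is admissible for all data. We do not assume that the uncontrolled solution starting from $Z_0$ exists up to time $T$. The control has $d$ components, and we give no bound on its size for large data.

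### 1.2 Localization of the force for the coupled system

The main step shows that a localized force can imitate any distributed force. For two solutions on $[0,T]$, set
$$\mathbf d(Z,Z^*)=\operatorname{dist}(Z(T),Z^*(T))+\sup_{t\in[0,T]}\|(\eta-\eta^*,\xi-\xi^*)(t)\|_{H^3\times H^1}.$$

**Theorem 1.4.** *Let $Z^*$ be a strong solution on $[0,T]$ with an arbitrary force, and let $\omega$ be a ball with $\overline\omega\subset\Omega_{\eta^*(t)}$ for all $t$. For every $\varepsilon>0$ there is a strong solution $Z$, controlled from $\omega$, with $Z(0)=Z^*(0)$ and $\mathbf d(Z,Z^*)<\varepsilon$.*

Consequently, one can approach any state while the wall follows any prescribed motion.

**Corollary 1.5.** *Let $Z_i=(u_i,\eta_i,\xi_i)\in\mathcal Z$ for $i=0,1$. Let $\zeta\in C([0,T];\dot H^3)$, $\zeta>-1$, join $\eta_0$ to $\eta_1$, and let $\omega$ be a ball with $\overline\omega\subset\Omega_{\zeta(t)}$ for all $t$. For every $\varepsilon>0$ there is a strong solution, controlled from $\omega$, with*
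$$Z(0)=Z_0,\qquad \operatorname{dist}(Z(T),Z_1)+\sup_t\|\eta(t)-\zeta(t)\|_{H^3}<\varepsilon .$$

### 1.3 Further results – Moving a force in the Navier–Stokes equations

Theorem 1.4 follows from a statement that involves no boundary condition. For a ball $B\subset\mathbb R^d$, let
$$\mathbb X_t=H^1(0,t;L^2(B))\cap L^2(0,t;H^2(B))\cap C([0,t];H^1(B)),$$
with the sum of the three norms. A *solution in $B$* is a pair in $\mathbb X_T\times L^2(0,T;H^1(B))$ that satisfies the first line of (1.1) in $(0,T)\times B$.

**Theorem 1.6.** *There are $L>4$ and $\kappa_0\in(0,1/2)$, depending only on $d$, with the following property. Let $r>0$, $|a-a'|\le\kappa_0r$ and $B=B(a,Lr)$. Let $F_0\in L^2((0,T)\times B)$, and let $w\in C_c^\infty([0,T]\times B(a',2r))$ be divergence free.*

*Suppose that, for each $h$ near $0$ in $L^2((0,T)\times B)$, we are given a solution $(z[h],p[h])$ in $B$ with force $F_0+w+h$, and that for some constant $C$,*
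$$\|z[h_1]-z[h_2]\|_{\mathbb X_t}\le C\|h_1-h_2\|_{L^2((0,t)\times B)}\qquad(0<t\le T).\tag{1.2}$$
*Then there are $h_n\to0$ and solutions $(u_n,p_n)$ in $B$ with force $F_0+f_n$ such that:*

1. *$f_n$ is supported in $B(a,2r)$;*
2. *$(u_n,p_n)=(z[h_n],p[h_n])$ near $\partial B$;*
3. *$u_n=z[h_n]$ at $t=0$ and at $t=T$.*

The surroundings of the ball enter only through the stability estimate (1.2). The fields $u_n$ are very large inside $B$, but the plate sees only the small force $h_n$.

### 1.4 Scientific context

Strong solutions of (1.1) are studied in [5, 13, 17], and feedback stabilization in [19]. Local null-controllability for $d=2$ is proved in [7] with controls on the fluid and on the beam, and in [8] with one scalar control in the fluid. Local results for a rigid body immersed in a fluid are given in [6, 15]. We know of no earlier controllability result for (1.1) with large data.

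In a fixed domain, small-time global controllability of the Navier–Stokes equations is a question of J.-L. Lions. It was settled for Navier slip conditions in [10], following [9]. For rigid no-slip walls it was settled very recently by Huang, Liu and Zhuo [14] and by Liao, Lü, Wang and Zhang [16]. Both papers transport the velocity, viewed as a one-form, into the control region and back. In [14] this transport is produced by the Stokes drift of oscillating potential flows, an effect familiar from [11].

We use the same mechanism. In [14, 16], however, the oscillations reach the wall, where boundary layers must be constructed. In (1.1) they would also exert a large pressure on the plate and move the domain. Two ingredients allow us to avoid this. First, we produce the drift from explicit multipoles of high degree, which can be cut off inside a ball with an exponentially small error. Second, we remove the oscillations from the equation by an exact change of unknown supported in that ball.

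The final, local step uses analyticity instead of Carleman estimates. It combines Angenent's parameter trick [2] with propagation of smallness and telescoping series, as in [3, 12, 18], and with a quadratic iteration as in [1].

Section 2 contains the well-posedness theory. In Section 3 we derive Theorem 1.4 and Corollary 1.5 from Theorem 1.6. Section 4 establishes an observability inequality and Theorem 1.2. Theorem 1.6 is proved in Section 5, independently of the other sections.

**Notation.** We write $(\nabla v)_{ij}=\partial_jv_i$, $(\operatorname{div}S)_i=\sum_j\partial_jS_{ij}$ and $\operatorname{Rot}v=\nabla v-(\nabla v)^\top$. Thus $\operatorname{div}\operatorname{Rot}$ annihilates gradients and equals $\Delta$ on divergence-free fields. The symbol $\lesssim$ stands for an inequality up to a constant, whose dependence is specified where needed.

## 2 Functional setting

### 2.1 Change of variables

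A *chart* consists of $\eta_*\in\dot H^3$ with $\eta_*>-1$ and of $\chi\in C^\infty([0,1])$ with $\chi(0)=0$ and $\chi(1)=1$. Set
$$\Lambda_\eta(y)=\big(y',\,y_d(1+\eta_*)+\chi(y_d)(\eta-\eta_*)\big),\qquad J_\eta=\det\nabla\Lambda_\eta,\qquad M_\eta=J_\eta^{-1}\nabla\Lambda_\eta .$$
The domain of the chart is the open convex set of $\eta\in\dot H^3$ such that $J_\eta>0$ on $\overline\Omega$. For such $\eta$, the map $\Lambda_\eta$ is a $C^1$ diffeomorphism from $\Omega$ onto $\Omega_\eta$.

The *standard chart* is $\chi(s)=s$. It contains every $\eta>-1$ and commutes with horizontal translations. A chart is *adapted* to a compact set $K$ if $\chi=0$ on $[0,1-\delta]$ and $K\subset\{0<x_d<(1-\delta)(1+\eta_*)\}$. In an adapted chart, the change of variables near $K$ does not depend on $\eta$.

We use the Piola transform
$$u\circ\Lambda_\eta=M_\eta v,\qquad p\circ\Lambda_\eta=q,\qquad f\circ\Lambda_\eta=G.\tag{2.1}$$
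It preserves the divergence-free condition. It also preserves the boundary conditions, since $M_\eta e_d=e_d$. With $\varsigma(s)=3s^2-2s^3$, the field
$$\mathcal E\xi=\big(-\varsigma'(y_d)\nabla'\Delta'^{-1}\xi,\ \varsigma(y_d)\xi\big)$$
is a divergence-free lifting of these conditions, bounded from $\dot H^s$ to $H^s(\Omega)$.

Let $V^0$ be the space of divergence-free fields in $L^2(\Omega)$ with zero normal trace, and let $V^s=V^0\cap H^1_0\cap H^s$ for $1\le s\le2$. Define
$$\mathscr H^s=\{Y=(v,\eta,\xi)\in H^s(\Omega)\times\dot H^{s+2}\times\dot H^s:\ v-\mathcal E\xi\in V^s\},\qquad\mathbb F=L^2(\Omega)\times\dot H^2\times L^2(\mathcal I).$$
Subtracting $\mathcal E\xi$ shows that $[\mathscr H^0,\mathscr H^2]_{1/2}=\mathscr H^1$. Each chart is a homeomorphism from an open subset of $\mathcal Z$ onto an open subset of $\mathscr H^1$. For $I=[t_0,t_1]$, let
$$\mathbb E(I)=\big(H^1(I;\mathscr H^0)\cap L^2(I;\mathscr H^2)\cap C(I;\mathscr H^1)\big)\times L^2(I;H^1(\Omega)),$$
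with the sum of the four norms. By interpolation,
$$\|Y\|_{L^2(I;\mathscr H^{7/4})}\lesssim|I|^{1/8}\|(Y,q)\|_{\mathbb E(I)}.\tag{2.2}$$

System (1.1) becomes
$$\mathcal M(\eta)\partial_tY+\mathcal A(\eta)(Y,q)+\mathcal Q(\eta)(Y,Y)=(G,0,0).\tag{2.3}$$
To define the operators, let $(u,p)$ be obtained from $(v,q)$ by (2.1) with $\zeta$ in place of $\eta$, and let $\nabla_\zeta=(\nabla\Lambda_\zeta)^{-\top}\nabla$. Then
$$
\begin{aligned}
\mathcal M(\zeta)Y&=(M_\zeta v,\ \eta,\ \xi),\\
\mathcal A(\zeta)(Y,q)&=\big((-\nu\Delta u+\nabla p)\circ\Lambda_\zeta,\ -\xi,\ \Delta'^2\eta-\alpha\Delta'\xi+e_d\cdot\mathbb T(u,p)N_\zeta|_{x_d=1+\zeta}\big),\\
\mathcal Q(\zeta)(Y,\tilde Y)&=\big((\partial_\zeta M_\zeta[\xi])\tilde v+((M_\zeta v-\chi\xi e_d)\cdot\nabla_\zeta)(M_\zeta\tilde v),\ 0,\ 0\big).
\end{aligned}
$$
The entries of $\nabla\Lambda_\zeta$ lie in the algebra $H^2(\Omega)$, which acts on $H^s(\Omega)$ for $0\le s\le2$. Moreover $H^{7/4}\subset L^\infty\cap W^{1,3}$ and $H^1\subset L^6$. Hence
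$$\mathcal M(\zeta):\mathscr H^0\to\mathbb F,\qquad\mathcal A(\zeta):\mathscr H^2\times H^1\to\mathbb F,\qquad\mathcal Q(\zeta):\mathscr H^1\times\mathscr H^{7/4}\to\mathbb F$$
are bounded and depend analytically on $\zeta\in\dot H^3$. The same product estimates show that strong solutions lying in a chart correspond exactly to solutions of (2.3) in $\mathbb E$.

### 2.2 The linear system in a frozen domain

Set $\mathcal P_\zeta(Y,q)=\mathcal M(\zeta)\partial_tY+\mathcal A(\zeta)(Y,q)$.

**Proposition 2.1.** *The map $(Y,q)\mapsto(\mathcal P_\zeta(Y,q),Y(t_0))$ is an isomorphism from $\mathbb E(I)$ onto $L^2(I;\mathbb F)\times\mathscr H^1$. If $Y(t_0)=0$ and $\gamma\ge0$, then*
$$\|(Y,q)\|_{\mathbb E(I)}+\gamma\|Y\|_{L^2\mathscr H^0}+\gamma^{1/2}\|Y\|_{L^2\mathscr H^1}\lesssim\|\mathcal P_\zeta(Y,q)+\gamma\mathcal M(\zeta)Y\|_{L^2\mathbb F}.\tag{2.4}$$
*All bounds are uniform in $I$ and $\gamma$, and locally uniform in $\zeta$.*

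*Proof.* We first check that the stationary Stokes operator of $\Omega_\zeta$ is an isomorphism from $V^2\times(H^1/\mathbb R)$ onto $L^2$. It is injective by the energy identity. In the standard chart its leading coefficients are continuous, and its other terms are bounded by $\|v\|_{H^{7/4}}$. Freezing the coefficients gives the usual $H^2\times H^1$ estimate up to compact terms. The operator is therefore semi-Fredholm. Its index is constant along $s\zeta$, $0\le s\le1$, and vanishes for $s=0$.

Now transport the spaces to $\Omega_\zeta$ by (2.1), and give $\mathbb F$ the norm $(\|u\|^2+\|\Delta'\eta\|^2+\|\xi\|^2)^{1/2}$, built from $L^2$ norms. By the Helmholtz decomposition, the orthogonal complement of $\mathscr H^0$ is
$$\{(\nabla p,\,0,\,-p|_{x_d=1+\zeta}):\ p\in H^1(\Omega_\zeta)\}.$$
Projecting onto $\mathscr H^0$ thus eliminates the pressure and gives an equation $Y'=AY+F$. The complementary projection recovers $p$.

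The operator $A:\mathscr H^2\to\mathscr H^0$ is invertible. Indeed, its second line gives $\xi\in\dot H^2$, the Stokes problem gives $u$ and $\nabla p$, and the third line gives $\eta$ and the constant in $p$.

Let $\operatorname{Re}\lambda\ge0$ and $(\lambda-A)Y=F$. Put $m=-\Delta'\eta$ and $E=\|F\|\,\|Y\|$. For $(\phi,0,\psi)\in\mathscr H^1$,
$$\lambda(u,\phi)+\lambda(\xi,\psi)+2\nu(Du,D\phi)+\alpha(\nabla'\xi,\nabla'\psi)+(\nabla'm,\nabla'\psi)=(F_1,\phi)+(F_3,\psi).$$
We also have $\lambda\|m\|^2-(\nabla'\xi,\nabla'm)=-(\Delta'F_2,m)$. Take $(\phi,\psi)=(u,\xi)$. The sum of the real parts of the two identities gives $\|Du\|^2+\|\nabla'\xi\|^2\lesssim E$. Their moduli then give
$$|\lambda|\,\|Y\|^2\lesssim E+E^{1/2}\|\nabla'm\|.$$
Next take $\psi=m$, with $\phi$ the transform of $\mathcal Em$. This gives
$$\|\nabla'm\|^2\lesssim|\lambda|\,\|Y\|^2+E^{1/2}\|\nabla'm\|+E.$$
Hence $\|\nabla'm\|^2\lesssim E$, and then $|\lambda|\,\|Y\|\lesssim\|F\|$.

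Since $A$ is invertible, the closed right half-plane lies in its resolvent set, and there
$$|\lambda|\,\|Y\|_{\mathscr H^0}+\|Y\|_{\mathscr H^2}\lesssim\|F\|_{\mathscr H^0}.$$
Plancherel's theorem on the line $\operatorname{Re}\lambda=\gamma$, interpolation and the trace theorem give the assertions. Local uniformity in $\zeta$ follows from a Neumann series. ∎

### 2.3 The nonlinear system

Let $\mathcal G_I(Y,q)$ be the pair formed by the left side of (2.3) and by $Y(t_0)$. This map is analytic on an open subset of $\mathbb E(I)$.

**Proposition 2.2.** *Fix a chart.*

*(i) For every initial state in the chart and every $G\in L^2$, equation (2.3) has a solution on a short interval. Solutions are unique.*

*(ii) Let $(Y,q)$ be a solution on $[0,T]$. For $I\subset[0,T]$, the derivative of $\mathcal G_I$ at $(Y,q)$ is invertible, uniformly in $I$. All data in a ball around $(G,Y(t_0))$ give solutions on $I$. The radius of this ball, and bounds on the first two derivatives of the solution map, can be taken independent of $I$.*

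*Proof.* At any $(Y,q)$, estimate (2.2) shows that the derivative of $\mathcal G_I$ differs from the isomorphism of Proposition 2.1 by an operator of norm at most
$$C\Big(\sup_I\|\eta-\zeta\|_{H^3}+\|\partial_tY\|_{L^2(I;\mathscr H^0)}+\|(Y,q)\|_{L^2(I;\mathscr H^2\times H^1)}+|I|^{1/8}\Big).$$
Here $C$ depends on bounds for $\|Y\|_{C(I;\mathscr H^1)}$, $\|\zeta\|_{H^3}$, $1/J_\eta$ and $1/J_\zeta$. For $\zeta=\eta(t_0)$, this quantity tends to zero with $|I|$, uniformly in $t_0$.

Existence follows by contraction in a small ball around the solution of the frozen linear problem, whose residual in (2.3) tends to zero with $|I|$. Uniqueness follows from the mean value inequality on the segment joining two solutions. For (ii), we invert the derivative on short intervals, concatenate, and apply the inverse function theorem. ∎

Suppose that a force $f$ is supported in a compact set that stays inside the fluid. In an adapted chart, $G$ is then independent of the solution. Covering $[0,T]$ by finitely many such charts, we see that the solution with force $f$ is unique. It also exists for nearby initial states and depends continuously on them.

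## 3 Localization of the force for the coupled fluid and plate system

In this section we assume Theorem 1.6.

### 3.1 Removing one ball at a time – Proof of Theorem 1.4

Call a solution *approximable* if it satisfies the conclusion of Theorem 1.4. A $\mathbf d$-limit of approximable solutions with the same initial state is approximable.

A solution is also approximable if its restrictions to $[0,t_1]$ and $[t_1,T]$ are. To see this, choose the control on $[t_1,T]$ first. Then choose the accuracy on $[0,t_1]$ by continuous dependence on the state at time $t_1$.

**Step 1: reduction to one adapted chart.** In the standard chart, replace $G$ by $\mathbf 1_{\{\delta<y_d<1-\delta\}}G$. By Proposition 2.2, it suffices to treat the resulting solutions for small $\delta$.

Fix $\chi$ vanishing on $[0,1-\delta/4]$ and divide $[0,T]$ into short intervals. On each interval, let $\eta_*$ be the initial displacement. The solution stays in the chart $(\eta_*,\chi)$. Both $\overline\omega$ and the support of the force lie in the connected compact set
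$$K=\{\tfrac\delta2(1+\eta_*)\le x_d\le(1-\tfrac\delta2)(1+\eta_*)\}.$$
It suffices to treat one such interval, which we rename $[0,T]$.

Let $a_0$ be the centre of $\omega$. Choose $r$ so small that $B(a_0,2r)\Subset\omega$, that $Lr<1$, and that the chart is adapted to the closed $Lr$-neighbourhood of $K$. By connectedness, there are $a_1,\dots,a_m\in K$ with two properties: the balls $B_i=B(a_i,2r)$, $0\le i\le m$, cover $K$, and each $a_i$ with $i\ge1$ lies within $\kappa_0r$ of some $a_j$ with $j<i$.

**Step 2: a density property.** For such $i$ and $j$, consider the fields $w+\nabla\pi+g$, where $w\in C_c^\infty(B_i)$ is divergence free, $\pi\in C_c^\infty(B_i)$ and $g\in C_c^\infty(B_i\cap B_j)$. They are dense in $L^2(B_i)$. Indeed, a field orthogonal to all of them is curl free and divergence free, hence harmonic, and it vanishes on $B_i\cap B_j$. Taking finite sums with smooth coefficients in time gives density in $L^2((0,T)\times B_i)$.

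**Step 3: induction.** We show that every solution in the chart whose force vanishes outside $B_0\cup\dots\cup B_i$ is approximable. This is clear for $i=0$.

Let $i\ge1$. By Step 2 and Proposition 2.2, we may assume that the force is $F_0+w+\nabla\pi$, where $F_0$ vanishes outside $B_0\cup\dots\cup B_{i-1}$ and $w,\pi$ are as above. Subtracting $\pi$ from the pressure removes the last term and does not affect the plate.

Put $B=B(a_j,Lr)$. For small $h\in L^2((0,T)\times B)$, let $Z[h]$ solve (1.1) with force $F_0+w+h$ and the given initial state. Let $(z[h],p[h])$ be the restrictions of its velocity and pressure to $B$.

Because the chart is adapted, Proposition 2.2(ii) on $[0,t]$ gives (1.2). Apply Theorem 1.6 with $a=a_j$ and $a'=a_i$, and replace $(z[h_n],p[h_n])$ by $(u_n,p_n)$ inside $B$.

The result is a strong solution of (1.1) with force $F_0+f_n$, so it is approximable by the induction hypothesis. It has the same initial state, final state and plate motion as $Z[h_n]$. Since $\mathbf d(Z[h_n],Z[0])\to0$, the solution $Z[0]$ is approximable. ∎

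### 3.2 A reference trajectory – Proof of Corollary 1.5

We work in the standard chart, where $Z_1$ reads $(v_1,\eta_1,\xi_1)$. Choose $v^1\in V^2$ close to $v_1-\mathcal E\xi_1$ in $V^1$. Choose a smooth $\eta^1$ close to $\zeta$ in $C([0,T];\dot H^3)$. By modifying $\eta^1$ on a short interval before $T$, we can also make $\partial_t\eta^1(T)$ close to $\xi_1$ in $\dot H^1$.

Let $(v^0,\eta^0,\xi^0)$ be the local uncontrolled solution starting from $Z_0$. Let $\varrho(t)\in[0,1]$ be a smooth cutoff, equal to $1$ near $0$ and supported in a very short interval. Set
$$\eta^*=\varrho\eta^0+(1-\varrho)\eta^1,\qquad v^*=\varrho(v^0-\mathcal E\xi^0)+(1-\varrho)v^1+\mathcal E\partial_t\eta^* .$$
Write $P=\partial_t^2+\Delta'^2-\alpha\Delta'\partial_t$. By (1.1) and the trace theorem, $P\eta^0\in L^2H^{1/2}$. The commutator
$$[P,\varrho]\eta^0=2\varrho'\xi^0+\varrho''\eta^0-\alpha\varrho'\Delta'\eta^0$$
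lies in the same space. Hence $P\eta^*\in L^2(0,T;H^{1/2})$.

We can therefore choose $q^*\in L^2(0,T;H^1(\Omega))$ whose trace makes the plate equation hold. Define the force by the momentum equation. We obtain a strong solution that starts at $Z_0$, ends near $Z_1$ and has displacement close to $\zeta$. Theorem 1.4 applies to it. ∎

## 4 Observability inequality for the coupled system

Let $(\bar Y,\bar q)$ be the target trajectory of Theorem 1.2, written in the standard chart. Fix a compact interval $I_0\subset(0,T)$ and a non-empty open set $\mathcal O=\omega'\times(s_1,s_2)\Subset\Omega$. The constants in this section may depend on these objects. They do not depend on the small time $\tau$ or on the final time $t_1\in I_0$.

### 4.1 Tangential analyticity

Let $\mathsf T_ag(y)=g(y'+a,y_d)$.

**Lemma 4.1.** *The map $(t,a)\mapsto\mathsf T_a(\bar Y,\bar q)(t)$ is analytic from $(0,T)\times\mathbb R^{d-1}$ to $\mathscr H^2\times H^1$. Moreover, $\bar v$ is smooth on $(0,T)\times\overline\Omega$.*

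*Proof.* Let $T'<T$. For $(\lambda,a)$ near $(1,0)$, the function $t\mapsto\mathsf T_{ta}(\bar Y,\bar q)(\lambda t)$ has initial state $\bar Y(0)$. It solves (2.3) with $G=0$ and with $\partial_t$ replaced by $\lambda^{-1}(\partial_t-a\cdot\nabla')$. It depends continuously on $(\lambda,a)$ in $\mathbb E([0,T'])$.

By Proposition 2.2(ii) and the implicit function theorem, this dependence is analytic. The derivatives at $(1,0)$ are $t^{j+|\beta|}\partial_t^j\partial'^\beta(\bar Y,\bar q)$. Cauchy's estimates and Sobolev embedding in time give the first assertion.

In particular, the change of variables is smooth. Applying $\operatorname{div}\operatorname{Rot}$ to the momentum equation gives
$$(\partial_t-\nu\Delta)\Delta\bar u+\operatorname{div}\operatorname{Rot}\operatorname{div}(\bar u\otimes\bar u)=0,$$
which can be solved for $\partial_d^4\bar v$. Suppose that all $(t,y')$-derivatives of $\bar v$ are $H^k$ in $y_d$, with $k\ge2$. Then those of $\partial_d^4\bar v$ are $H^{k-3}$ in $y_d$, so those of $\bar v$ are $H^{k+1}$. Induction concludes the proof. ∎

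The linearization of (2.3) at $(\bar Y,\bar q)$ is
$$\mathbb L=\mathcal P_{\bar\eta(t)}+\mathcal B(t),$$
where $\mathcal B(t):\mathscr H^{7/4}\to\mathbb F$ depends analytically on $(\bar Y,\partial_t\bar Y,\bar q)(t)$ and has zero second component. Let $\mathcal U(t,s)$ be the evolution operator of $\mathbb L$ on $\mathscr H^1$.

For $\ell\in(\mathscr H^1)'$, Proposition 2.2(ii) defines the *adjoint state* $\Xi=(\varphi,\psi_1,\psi_2)\in L^2(t_0,t_1;\mathbb F)$ by
$$\ell(Y(t_1))=\int_{t_0}^{t_1}(\mathbb L(Y,q),\Xi)_{\mathbb F}\,dt\qquad\text{for all }(Y,q)\in\mathbb E([t_0,t_1])\text{ with }Y(t_0)=0.\tag{4.1}$$
Increasing $t_0$ only restricts $\Xi$. Until Section 4.3 we translate time so that $t_1=0$, and we set $I=(-\tau,-\tau/2)$.

**Lemma 4.2.** *There is $C$ such that, with $M=e^{C/\tau}\|\ell\|$,*
$$\|\partial_t^j\partial'^\beta\Xi\|_{L^2(I;\mathbb F)}\le M\,C^{j+|\beta|}(j!)^2\beta!\qquad\text{for all }j,\beta.\tag{4.2}$$

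*Proof.* For real $(\lambda,a)$ near $(1,0)$, put $(\mathsf Sg)(t)=\mathsf T_{at/\tau}g(\lambda t)$ on $(-\tau,0)$. Then $\mathsf S\mathbb L=\mathbb L_{\lambda,a}\mathsf S$. Here $\mathbb L_{\lambda,a}$ is obtained from $\mathbb L$ by applying $\mathsf S$ to $(\bar Y,\partial_t\bar Y,\bar q)$ and replacing $\partial_t$ by $\lambda^{-1}(\partial_t-\tau^{-1}a\cdot\nabla')$. By (4.1), the adjoint state of $\ell$ for $\mathbb L_{\lambda,a}$ is $\lambda\mathsf S\Xi$.

By Lemma 4.1, $\mathbb L_{\lambda,a}$ extends holomorphically to $|\lambda-1|+|a|<c$, with $c$ independent of $\tau$. Take $\gamma=\tau^{-2}$, and give the pairs $(Y,q)$ with $Y(-\tau)=0$ the norm on the left of (2.4). Since $\tau^{-1}=\gamma^{1/2}$, estimate (2.2) gives
$$\big\|e^{-\gamma t}\mathbb L_{\lambda,a}e^{\gamma t}-\mathcal P_{\bar\eta(0)}-\gamma\mathcal M(\bar\eta(0))\big\|\lesssim|\lambda-1|+|a|+\tau^{1/8}.$$
For small $c$ and $\tau$, the operator $\mathbb L_{\lambda,a}$ with zero initial value is therefore invertible, with inverse bounded by $Ce^{1/\tau}$.

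Hence $\mathsf S\Xi$ extends holomorphically in $(\lambda,a)$, and is bounded by $Ce^{1/\tau}\|\ell\|$ in $L^2(-\tau,0;\mathbb F)$. Its derivatives at $(1,0)$ are $t^j(t/\tau)^{|\beta|}\partial_t^j\partial'^\beta\Xi$. We conclude by Cauchy's estimates and the inequality $\tau^{-j}\le j!\,e^{1/\tau}$. ∎

### 4.2 Propagation of smallness

**Proposition 4.3.** *There are $C>0$ and $\theta\in(0,1)$ such that*
$$\|\ell\circ\mathcal U(0,-\tau)\|\le e^{C/\tau}\|\varphi\|_{L^2((-\tau,0)\times\mathcal O)}^\theta\|\ell\|^{1-\theta}.\tag{4.3}$$

*Proof.* Call a quantity *small* if it is at most $C\|\varphi\|^\theta_{L^2(I\times\mathcal O)}M^{1-\theta}$ for some constants $C$ and $\theta\in(0,1)$.

**Step 1: an equation without pressure.** Test (4.1) with compactly supported $q$ and $Y=(v,0,0)$. We find that $\hat\varphi=(\varphi/J_{\bar\eta})\circ\Lambda_{\bar\eta}^{-1}$ is divergence free and solves the adjoint Oseen equation up to a gradient. Therefore
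$$(\partial_t+\nu\Delta)\Delta\hat\varphi+\operatorname{div}\operatorname{Rot}\big((\bar u\cdot\nabla)\hat\varphi-(\nabla\bar u)^\top\hat\varphi\big)=0.$$
In the variables $y$, this reads
$$\partial_d^4\varphi=\sum c_{j\beta k}\,\partial_t^j\partial'^\beta\partial_d^k\varphi,\qquad j\le1,\quad k\le3,\quad 2j+|\beta|+k\le4,\tag{4.4}$$
with matrix coefficients that are smooth up to the boundary.

Let $n_{k,m}$ be the sum of the norms in $H^k(0,1;L^2(I\times\mathcal I))$ of the $(t,y')$-derivatives of $\varphi$ of order at most $m$. On $(0,1)$ we have $\|g\|_{H^{k+1}}\lesssim\|g''''\|_{H^{k-3}}+\|g\|_{L^2}$, so (4.4) gives $n_{k+1,m}\lesssim n_{k,m+4}$. By (4.2), it follows that $\|\varphi\|_{H^{10}(I\times\Omega)}\lesssim M$.

**Step 2: frequency localization.** Define
$$\varrho(t)=\exp\Big(-\frac1{t+\tau}-\frac1{-\tau/2-t}\Big)\quad\text{on }I,$$
and $\varrho=0$ elsewhere. Uniformly in $\tau$, we have $|\varrho^{(j)}|\le C^{j+1}(j!)^2$. Distinguishing whether $\operatorname{dist}(t,\partial I)\ge1/\mu$ or not, we also have
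$$|\varrho'|\le\mu^2\varrho+Ce^{-\mu/2}\qquad(\mu\ge1).\tag{4.5}$$

The function $\Psi=\varrho\varphi$ satisfies bounds of the form (4.2). Consider its part with time frequency above $\mu^2$ or horizontal frequency above $\mu$. This part is $O(Me^{-c\mu})$ in $L^2$ and $O(M)$ in $H^{10}$. It is therefore $O(Me^{-c\mu})$ in $H^5$, with a smaller $c>0$.

Write $|\cdot|_s$ for the $L^2$ norm in $(t,y')$ at $y_d=s$. By the trace theorem, for derivatives of total order at most four,
$$|\partial_t^j\partial'^\beta\partial_d^k\Psi|_s\le\mu^{2j+|\beta|}|\partial_d^k\Psi|_s+CMe^{-c\mu}.\tag{4.6}$$

**Step 3: vertical propagation.** Let $E_\mu(s)=\sum_{k\le3}\mu^{-k}|\partial_d^k\Psi|_s$. Multiplying (4.4) by $\varrho$ and using (4.5) and (4.6), we obtain
$$|E_\mu'|\le C_1\mu E_\mu+CMe^{-c\mu}.$$
We have $E_\mu\le E_1\le\mu^3E_\mu$. For $|s-s_0|\le c/(4C_1)$, Gronwall's lemma thus gives
$$E_1(s)\lesssim e^{c\mu/2}E_1(s_0)+Me^{-c\mu/2}\qquad(\mu\ge1).$$
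Since $E_1\lesssim M$, optimizing in $\mu$ yields
$$E_1(s)\lesssim(E_1(s_0)M)^{1/2}.\tag{4.7}$$

**Step 4: horizontal propagation.** We recall the classical propagation of smallness for analytic functions (see [3, 20]). If $|\partial^\beta g|\le MC_0^{|\beta|}\beta!$ on $\mathcal I$, then
$$\|g\|_{L^\infty(\mathcal I)}\le C\|g\|_{L^2(\omega')}^\theta M^{1-\theta},$$
where $C$ and $\theta\in(0,1)$ depend only on $C_0$ and $\omega'$.

Apply this to the pairings of $\Psi(\cdot,y',\cdot)$ with unit vectors of $L^2(I\times(s_1,s_2))$. It shows that $\Psi$ is small in $L^2(I\times\mathcal I\times(s_1,s_2))$. By interpolation with the $H^{10}$ bound, $E_1(s_1)$ is small. Finitely many applications of (4.7) show that $\|\varrho\varphi\|_{L^2(I\times\Omega)}$ is small.

**Step 5: the plate components.** Test (4.1) with $Y=0$ and $q=\varrho^2\psi_2(t,y')$. Since $\mathbb L(0,q)=(\nabla_{\bar\eta}q,0,-q)$, we get
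$$\|\varrho\psi_2\|^2_{L^2}\lesssim M\|\varrho\varphi\|_{L^2}.$$
Next test with $q=0$ and $Y=\varrho^2(\mathcal E\psi_1,0,\psi_1)$. The second component of $\mathbb L(Y,0)$ is $-\varrho^2\psi_1$, so
$$\|\varrho\psi_1\|_{L^2H^2}^2\lesssim M\big(\|\varrho\varphi\|_{L^2}+\|\varrho\psi_2\|_{L^2}\big).$$
Hence $\|\varrho\,\Xi\|_{L^2\mathbb F}$ is small.

Finally, let $\mathbb L(Y,q)=0$ on $(-\tau,0)$. Test (4.1) with $(Y,q)$ multiplied by $\int_{-\tau}^t\varrho$. This gives
$$\ell(Y(0))\int_I\varrho=\int_I(\mathcal M(\bar\eta)Y,\varrho\,\Xi)_{\mathbb F}\,dt.$$
Since $\int_I\varrho\ge e^{-C/\tau}$, inequality (4.3) follows. ∎

### 4.3 Exact controllability – Proof of Theorem 1.2

**Proposition 4.4.** *If $[t_1-\tau,t_1]\subset I_0$ and $\tau$ is small, then*
$$\|\ell\circ\mathcal U(t_1,t_1-\tau)\|\le e^{C/\tau}\|\varphi\|_{L^2((t_1-\tau,t_1)\times\mathcal O)}.$$

*Proof.* Let $m(s)=\|\ell\circ\mathcal U(t_1,t_1-s)\|^2$. The adjoint state of the functional $\ell\circ\mathcal U(t_1,t_1-s)$ is the restriction of $\Xi$. By (4.3) and Young's inequality, there is $b>0$ such that, for $0\le s<s+\sigma\le\tau$,
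$$e^{-b/\sigma}m(s+\sigma)-e^{-(b+1)/\sigma}m(s)\le\int_{t_1-s-\sigma}^{t_1-s}\int_{\mathcal O}|\varphi|^2 .$$
Apply this between consecutive terms of the sequence $\tau(b/(b+1))^j$, $j\ge0$. The left sides telescope, and $m$ is bounded. Their sum is $e^{-b(b+1)/\tau}m(\tau)$. ∎

*Proof of Theorem 1.2.* Choose a ball $\omega_0\Subset\omega\cap\Omega_{\eta_0}\cap\Omega_{\bar\eta(T)}$. Choose $\mathcal O$ and an open neighbourhood of $\bar\eta(T)$ in $\dot H^3$ on which $\Lambda_\eta(\mathcal O)\subset\omega_0\Subset\Omega_\eta$. Take a short interval $I_0=[t_0,t_0+\tau]\subset(0,T)$ such that $\bar\eta(t)$ lies in this neighbourhood for all $t\ge t_0$.

Divide $I_0$ into consecutive intervals of lengths $\tau_j=\frac\tau3(\frac23)^j$, $j\ge0$. By Proposition 4.4 and duality, the linearized system is null-controllable in $\mathscr H^1$ on the $j$-th interval, from $\mathcal O$, at cost $e^{C/\tau_j}$.

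Let $\epsilon_j$ be the $\mathscr H^1$ norm of $Y-\bar Y$ at the start of that interval. Apply the corresponding linear control to (2.3). By Proposition 2.2(ii) and Taylor's formula, there is a constant $C$ such that, whenever $e^{C/\tau_j}\epsilon_j\le1$, the solution exists on the interval and
$$\|G\|_{L^2}+\|(Y-\bar Y,q-\bar q)\|_{\mathbb E}\le e^{C/\tau_j}\epsilon_j,\qquad\epsilon_{j+1}\le e^{C/\tau_j}\epsilon_j^2.$$
The numbers $\delta_j=e^{2C/\tau_j}\epsilon_j$ satisfy $\delta_{j+1}\le\delta_j^2$. If $\epsilon_0$ is small enough, the construction continues for all $j$ and the norms above have a small sum. We obtain a strong solution on $I_0$, with force supported in $\overline{\omega_0}$, that equals $\bar Z$ at time $t_0+\tau$.

It remains to make $\epsilon_0$ small. Apply Corollary 1.5 on $[0,t_0]$ with the ball $\omega_0$, the target $\bar Z(t_0)$, and the affine path $\zeta$ from $\eta_0$ to $\bar\eta(t_0)$. Along this path $\overline{\omega_0}\subset\Omega_{\zeta(t)}$, as required. After time $t_0+\tau$, set $f=0$ and follow $\bar Z$. ∎

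## 5 Moving a force in the Navier–Stokes equations

We now prove Theorem 1.6. A dilation of space changes only the viscosity, so we take $r=1$. Choose the origin so that $|a|=|a'|=1$, and write $B_s=B(0,s)$. Then
$$B_1\subset B(a,2),\qquad B(a',2)\subset B_3,\qquad a=e^{\kappa\mathsf J}a',$$
where $\mathsf J$ is the unit generator of the rotations of a plane and $0\le\kappa\le2\kappa_0$.

Fix a radial $\vartheta\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$, and put $\vartheta_s=\vartheta(\cdot/s)$. Throughout, $n$ is a large integer and $N=2^{50n}$. Constants are independent of $n$, and those written $C_d$ depend only on $d$. We set $[P,Q]=(P\cdot\nabla)Q-(Q\cdot\nabla)P$.

### 5.1 Some properties of multipoles

For $\ell\ge1$, let $\mathcal Y_\ell$ be the space of functions $\phi=|x|^{2-d-\ell}Y(x/|x|)$, where $Y$ is a real spherical harmonic of degree $\ell$. These functions are harmonic away from $0$. We give $\mathcal Y_\ell$ the norm of $L^2(\mathbb S^{d-1})$.

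By Euler's identity, the skew-symmetric matrix
$$S[\phi]=\ell^{-1}(x\otimes\nabla\phi-\nabla\phi\otimes x)$$
satisfies $\operatorname{div}S[\phi]=\nabla\phi$. Cutting off $S[\phi]$ therefore gives a divergence-free truncation of $\nabla\phi$. Derivatives of normalized spherical harmonics grow polynomially in $\ell$, so
$$|\partial^\beta\phi|+|\partial^\beta S[\phi]|\le C_\beta(2/|x|)^\ell\|\phi\|\qquad(|x|\ge1/2).\tag{5.1}$$

**Lemma 5.1.** *Let $(\phi_{\ell j})_j$ be an orthonormal basis of $\mathcal Y_\ell$, and let $\psi_{\ell j}=\mathsf Jx\cdot\nabla\phi_{\ell j}\in\mathcal Y_\ell$. Then*
$$\sum_j[\nabla\phi_{\ell j},\nabla\psi_{\ell j}]=-\gamma_\ell|x|^{-2(\ell+d)}\mathsf Jx,\qquad\inf_\ell\gamma_\ell>0.$$

*Proof.* For harmonic $\phi$ and $\psi$, we have $2[\nabla\phi,\nabla\psi]=\Delta(\phi\nabla\psi-\psi\nabla\phi)$. Since $\sum_j\phi_{\ell j}^2$ is radial, $\sum_j\phi_{\ell j}\psi_{\ell j}=0$. The sum in the statement thus equals $-\Delta(\Gamma\mathsf Jx)$, where $\Gamma=\sum_j\nabla\phi_{\ell j}\otimes\nabla\phi_{\ell j}$.

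The matrix field $\Gamma$ is $O(d)$-equivariant, so $\Gamma(x)$ acts on $x^\perp$ as a scalar. By homogeneity, and by integrating its tangential trace over the sphere,
$$\Gamma\mathsf Jx=c_\ell|x|^{-s}\mathsf Jx,\qquad s=2\ell+2d-2,\qquad c_\ell=\frac{\ell(\ell+d-2)\dim\mathcal Y_\ell}{(d-1)|\mathbb S^{d-1}|}.$$
Finally, $\Delta(|x|^{-s}\mathsf Jx)=s(s-d)|x|^{-s-2}\mathsf Jx$. ∎

### 5.2 An almost potential flow that rotates a ball

Fix a smooth function $g$ with $g=0$ on $[0,1/64]$ and $g=1$ on $[1/36,\infty)$. The field $W=g(|2x|^{-2})\mathsf Jx$ is divergence free, equals $\mathsf Jx$ on $B_3$, and vanishes outside $B_4$.

**Lemma 5.2.** *There is $R\ge8$, depending only on $d$, such that for large $n$ there is a smooth divergence-free field*
$$V(s,x)=\nabla\pi_V+V^{\rm in}+V^{\rm err},\qquad s\in[0,1],$$
*with the following properties.*

1. *The functions $\pi_V$ and $V^{\rm err}$ are smooth and supported in $B_R$, and $V^{\rm in}$ is supported in $B_1$.*
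2. *$\|V\|_{C^0_sC^1_x}\le N$ and $\|V^{\rm err}\|_{C^1_sC^2_x}\le N^{-10}$.*
3. *As $n\to\infty$, the flow $\Phi_s$ of $V$ converges in $C^0_sC^3_x$ to the flow of $\kappa W$.*

*Proof.* **Step 1: the rotation as a sum of brackets.** The Bernstein polynomials
$$g_n(\rho)=\sum_{m=0}^ng(m/n)\binom nm\rho^m(1-\rho)^{n-m}$$
converge to $g$ in $C^k([0,1])$ for every $k$. Since $g$ vanishes on $[0,1/64]$, they contain only high powers:
$$g_n(\rho)=\sum_{n/64<m\le n}c_{nm}\rho^m,\qquad\sum_m|c_{nm}|\lesssim3^n.$$

Let $\mathcal T\phi=\operatorname{div}((\vartheta_R-\vartheta)S[\phi])$. Enumerate as $(P_i,Q_i)$, $i=1,2,\dots$, the $O(n^2)$ pairs
$$\Big(\mathcal T\phi_{\ell j},\ -\frac{\kappa\,c_{nm}}{4^m\gamma_\ell}\mathcal T\psi_{\ell j}\Big),\qquad n/64<m\le n,\quad\ell=m-d.$$
For large $n$ we have $\ell\ge n/65$. By (5.1),
$$M:=1+\sum_ii\big(\|P_i\|_{C^{10}}+\|Q_i\|_{C^{10}}\big)\le Cn^C12^n\le N^{1/10}.$$

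The difference $\mathcal T\phi-\nabla((\vartheta_R-\vartheta)\phi)$ is the sum of an inner part, supported in $B_{3/4}$, and an outer part, supported in $B_R\setminus B_{R/2}$. By (5.1), the outer parts of all the $P_i$ and $Q_i$ have total $C^{10}$ norm at most $Cn^C3^n(4/R)^{n/65}$. The same bound holds for the $P_i$ and $Q_i$ themselves on $|x|\ge R/2$. We fix $R$ so large that this bound is at most $N^{-12}$ for large $n$.

Lemma 5.1 gives
$$\sum_i[P_i,Q_i]=\kappa g_n(|2x|^{-2})\mathsf Jx\qquad\text{for }3/4\le|x|\le R/2.$$
We may therefore define a smooth divergence-free field by
$$W_n=\kappa\big(\vartheta+(1-\vartheta)g_n(|2x|^{-2})\big)\mathsf Jx\ \text{ in }B_1,\qquad W_n=\sum_i[P_i,Q_i]\ \text{ outside }B_{3/4}.$$
Then $W_n\to\kappa W$ in $C^9(\mathbb R^d)$. The field $V^0=W_n-\sum_i[P_i,Q_i]$ is divergence free, supported in $B_1$, and $O(M^2)$ in $C^9$.

**Step 2: averaging.** Set
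$$V=V^0+\partial_s\Theta,\qquad\Theta=\sum_i\sqrt{\frac2{iN}}\big(\sin(iNs)P_i-\cos(iNs)Q_i\big).$$
Properties 1 and 2 follow from the bounds above, with $V^{\rm err}$ the contribution of the outer parts.

The frequencies $iN$ are distinct. Separating the mean value of a trigonometric polynomial, we get
$$(\partial_s\Theta\cdot\nabla)\Theta=-\sum_i[P_i,Q_i]+\partial_s\Theta_2,\qquad\|\Theta_2\|_{C^0_sC^9_x}\lesssim M^2/N.$$
The maps $\Psi_s=\mathrm{id}-\Theta+\Theta_2$ tend to the identity in $C^0_sC^9_x$, and
$$(\partial_s+V\cdot\nabla)\Psi=W_n-(V^0\cdot\nabla)\Theta+(V\cdot\nabla)\Theta_2=W_n+O(M^3N^{-1/2})$$
in $C^0_sC^8_x$. Since $M\le N^{1/10}$, the map $\Psi_s\circ\Phi_s\circ\Psi_0^{-1}$ is the flow of a field that converges to $\kappa W$ in $C^0_sC^5_x$. Property 3 follows. ∎

### 5.3 An almost potential correction of the divergence

Set $L=(8R)^{81}$. Note that $B_{3L/4}\Subset B=B(a,L)$.

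**Lemma 5.3.** *For fields $v\in L^2$ supported in $\overline{B_R}$, there is a linear map*
$$v\mapsto\mathcal Cv=\nabla\pi_v+v^{\rm in}+v^{\rm err}$$
*such that $\operatorname{div}(v+\mathcal Cv)=0$ and*
$$\|\mathcal Cv\|_{H^k}\lesssim N^{1/8}\|v\|_{H^k}\quad(k=0,1,2),\qquad\|v^{\rm err}\|_{C^2}\lesssim N^{-10}\|v\|_{L^2}.$$
*The triple $(\pi_v,v^{\rm in},v^{\rm err})\in H^1\times C^2\times C^2$ depends linearly and continuously on $v\in L^2$ and is supported in $B_{3L/4}$. The field $v^{\rm in}$ is supported in $B_1$.*

*Proof.* Let $\pi=-\Delta^{-1}\operatorname{div}v$ be given by the Newtonian potential, so that $\|\nabla\pi\|_{H^k}\le\|v\|_{H^k}$. Outside $\overline{B_R}$ it is harmonic and $O(|x|^{1-d})$. On $|x|=2R$ it is $O(\|v\|_{L^2})$. Therefore
$$\pi=\sum_{\ell\ge1}\phi_\ell\quad(|x|>R),\qquad\phi_\ell\in\mathcal Y_\ell,\qquad\|\phi_\ell\|\lesssim(2R)^\ell\|v\|_{L^2}.$$
Let $m$ be the largest integer with $(8R)^m\le N^{1/8}$. Define
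$$
\begin{aligned}
\mathcal Cv&=\nabla\pi-\operatorname{div}\Big((1-\vartheta)\sum_{\ell\le m}S[\phi_\ell]+(1-\vartheta_L)\sum_{\ell>m}S[\phi_\ell]\Big),\\
\pi_v&=\pi-(1-\vartheta)\sum_{\ell\le m}\phi_\ell-(1-\vartheta_L)\sum_{\ell>m}\phi_\ell .
\end{aligned}
$$
Both vanish outside $B_{3L/4}$, and $\operatorname{div}\mathcal Cv=-\operatorname{div}v$. The difference $\mathcal Cv-\nabla\pi_v$ consists of a term containing $\nabla\vartheta$, which is $v^{\rm in}$, and a term containing $\nabla\vartheta_L$, which is $v^{\rm err}$.

By (5.1), the sums over $\ell\le m$ are $O((8R)^m\|v\|_{L^2})$ in $C^3$ on $|x|\ge1/2$. The sums over $\ell>m$ are $O((8R/L)^{m+1}\|v\|_{L^2})$ in $C^3$ on $|x|\ge L/2$. Since $(8R/L)^{m+1}=(8R)^{-80(m+1)}\le N^{-10}$, the estimates follow. ∎

### 5.4 An exact change of unknown – Proof of Theorem 1.6

We rotate the fluid, act in $B(a,2)$, and rotate back. This is repeated $N$ times, during a total time of at most $T/N$.

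**Step 1: the time profiles.** Choose $\sigma_0\in C_c^\infty((0,1);[0,1])$ and a smooth $k_0\ge0$ of integral $1$, with $\sigma_0=1$ on $\operatorname{supp}k_0$. Set
$$\sigma(t)=\sum_{j=0}^{N-1}\sigma_0\Big(\frac{N^2t}T-jN\Big),\qquad k(t)=N\sum_{j=0}^{N-1}k_0\Big(\frac{N^2t}T-jN\Big),\qquad b(t)=\int_0^t(k-1).$$
With $A=\operatorname{supp}\sigma$, we have
$$|A|\le T/N,\qquad|b|\le T/N,\qquad b(0)=b(T)=0,\qquad|\sigma'|\lesssim N^2,\qquad|\sigma''|\lesssim N^4.$$

The volume-preserving maps $X(t)=\Phi_{\sigma(t)}$ form the flow of $U=\sigma'V(\sigma,\cdot)$. They equal the identity outside $A\times B_R$. For large $n$, they and their inverses are bounded in $C^3(B)$, and $|\nabla X-I|\le C_d\kappa_0$.

We transport vector fields as one-forms:
$$X_*v=(\nabla X^{-1})^\top\,(v\circ X^{-1}).$$
The operators $X_*$ are uniformly bounded on $H^j(B)$ for $j\le2$, and their inverses have norm at most $C_d$ on $L^2(B)$. The chain rule gives $X_*\nabla\pi=\nabla(\pi\circ X^{-1})$, as well as
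$$\partial_t(X_*v)+(\operatorname{Rot}X_*v)U+\nabla(U\cdot X_*v)=X_*\partial_tv,\tag{5.2}$$
$$\operatorname{Rot}X_*v=(\nabla X^{-1})^\top\big((\operatorname{Rot}v)\circ X^{-1}\big)\nabla X^{-1}.\tag{5.3}$$
Where $k\ne0$ we have $X=\Phi_1$, which tends to $e^{\kappa\mathsf J}$ on $B_3$. Hence $kX_*w$ is supported in $B(a,2)$ for large $n$.

**Step 2: the new velocity.** Let
$$\mathcal S(v)=(\operatorname{Rot}v)v-\nu\operatorname{div}\operatorname{Rot}v.$$
For divergence-free $v$, we have $(v\cdot\nabla)v-\nu\Delta v=\mathcal S(v)+\nabla|v|^2/2$. Given a small $h$, write $z=z[h]$ and $\varpi=p[h]+|z|^2/2$. Then
$$\partial_t(z+bw)=F_0+h+kw+b\,\partial_tw-\mathcal S(z)-\nabla\varpi.\tag{5.4}$$
Define
$$\tilde z=X_*(z+bw),\qquad v=\tilde z-z-bw,\qquad u=U+\tilde z+\mathcal Cv.$$
The field $v$ is supported in $A\times\overline{B_R}$. By Lemma 5.3, $u$ belongs to $\mathbb X_T$ and is divergence free. It equals $z$ outside $B_{3L/4}$ and at $t=0,T$.

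Write $\equiv$ for equality up to a term $\nabla\pi+f$, where $\pi\in L^2H^1$ is supported in $B_{3L/4}$ and $f\in L^2L^2$ is supported in $B(a,2)$.

By Lemmas 5.2 and 5.3, $U+\mathcal Cv$ is the sum of a gradient, a field supported in $B_1$, and
$$e=\sigma'V^{\rm err}(\sigma,\cdot)+v^{\rm err}.$$
Thus $\partial_t(U+\mathcal Cv)\equiv\partial_te$, and $\operatorname{Rot}u=\operatorname{Rot}\tilde z+\operatorname{Rot}e$ outside $B_1$. It follows that
$$\partial_tu+\mathcal S(u)\equiv\partial_t\tilde z+(\operatorname{Rot}\tilde z)U+\mathcal S(\tilde z)+(\operatorname{Rot}\tilde z)\,\mathcal Cv+\mathcal R,$$
where
$$\mathcal R=\partial_te+(\operatorname{Rot}e)u-\nu\operatorname{div}\operatorname{Rot}e.$$
Identity (5.2) removes the large term containing $U$. With (5.4), we obtain
$$\partial_tu+\mathcal S(u)+\nabla(\varpi\circ X^{-1})\equiv F_0+X_*h-\mathcal H(h),\tag{5.5}$$
$$\mathcal H(h)=(F_0-X_*F_0)-bX_*\partial_tw+\big(X_*\mathcal S(z)-\mathcal S(\tilde z)\big)-(\operatorname{Rot}\tilde z)\,\mathcal Cv-\mathcal R.$$
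It therefore suffices to find fixed points $h_n\to0$ of $(X_*)^{-1}\mathcal H$. The pressure given by (5.5) then equals $p[h_n]$ outside $B_{3L/4}$, and all the conclusions of the theorem hold.

**Step 3: the small terms.** The fields $z[h]$ range over a bounded subset of $\mathbb X_T$. Each bound below holds for the size of a term in $L^2((0,t)\times B)$ and for its Lipschitz constant with respect to $z\in\mathbb X_t$, uniformly in $t\le T$.

From $\|\nabla v_1\|_{L^3}\lesssim\|v_1\|_{H^1}^{1/2}\|v_1\|_{H^2}^{1/2}$ and Hölder's inequality in time,
$$\big\|\mathbf 1_A|\nabla v_1||v_2|\big\|_{L^2L^2}\lesssim N^{-1/4}\|v_1\|_{L^\infty H^1\cap L^2H^2}\|v_2\|_{L^\infty H^1}.\tag{5.6}$$

- The first two terms of $\mathcal H$ do not depend on $h$. They tend to zero, because $|A|\to0$ and $b\to0$ uniformly.
- By (5.6) and Lemma 5.3, $(\operatorname{Rot}\tilde z)\,\mathcal Cv=O(N^{-1/8})$.
- Since $\|U\|_{C^0_tC^1_x}\lesssim N^3$, both $\partial_tv$ and $u$ are $O(N^3)$ in $L^2L^2$. Hence $e=O(N^{-6})$ in $H^1_tC^2_x\cap L^\infty_tC^2_x$, and $\mathcal R=O(N^{-3})$.
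- The difference $\mathcal S(X_*z)-\mathcal S(\tilde z)$ is $O(N^{-1})$.
- The quadratic part of $X_*\mathcal S(z)-\mathcal S(X_*z)$ vanishes at times outside $A$. It is $O(N^{-1/4})$ by (5.6).

The only remaining term is
$$\mathcal Kz=\nu\big(\operatorname{div}\operatorname{Rot}X_*z-X_*\operatorname{div}\operatorname{Rot}z\big).$$
By (5.3), at each time,
$$\|\mathcal Kz\|_{L^2}\le\mathbf 1_A\Big(C_d\kappa_0\,\nu\|\nabla\operatorname{Rot}z\|_{L^2(B_R)}+C\|z\|_{H^1(B)}\Big).\tag{5.7}$$
In particular, $\mathcal H(0)\to0$ in $L^2((0,T)\times B)$.

**Step 4: the viscous term and the contraction.** Let $z_i=z[h_i]$, and set
$$\dot z=z_1-z_2,\qquad\dot h=h_1-h_2,\qquad\dot Q=(\operatorname{Rot}z_1)z_1-(\operatorname{Rot}z_2)z_2.$$
By (1.2), $\dot z(0)=0$. The vorticity satisfies
$$(\partial_t-\nu\Delta)\operatorname{Rot}\dot z=\operatorname{Rot}(\dot h-\dot Q).$$
Testing with $\vartheta_{2R}^2\operatorname{Rot}\dot z$ gives, with all time norms taken over $(0,t)$,
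$$\nu\|\nabla\operatorname{Rot}\dot z\|_{L^2L^2(B_R)}\le C_d\|\dot h-\dot Q\|_{L^2L^2}+C\|\dot z\|_{L^2H^1}.\tag{5.8}$$
The interpolation inequality used for (5.6) also gives
$$\|\dot Q\|_{L^2L^2}^2\lesssim\|\dot z\|_{L^2H^1}\|\dot z\|_{\mathbb X_t}.$$

For $\gamma\ge1$, introduce the equivalent norm
$$\|h\|_\gamma=\sup_{0<t\le T}e^{-\gamma t}\|h\|_{L^2((0,t)\times B)}.$$
By (1.2), $\|\dot z\|_{\mathbb X_s}\lesssim e^{\gamma s}\|\dot h\|_\gamma$ for every $s$. Integrating in $s$ gives
$$\|\dot z\|_{L^2(0,t;H^1)}\lesssim\gamma^{-1/2}e^{\gamma t}\|\dot h\|_\gamma.$$
Combining this with (5.7), (5.8) and Step 3, we find
$$\big\|(X_*)^{-1}\big(\mathcal H(h_1)-\mathcal H(h_2)\big)\big\|_\gamma\le\big(C_d\kappa_0+C\gamma^{-1/4}+CN^{-1/8}\big)\|h_1-h_2\|_\gamma,$$
with $C$ independent of $\gamma$ and $n$.

Fix $\kappa_0$, depending only on $d$, so that $C_d\kappa_0\le1/4$. Then fix $\gamma$ so that $C\gamma^{-1/4}\le1/8$. For large $n$, the Lipschitz constant is at most $1/2$.

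Since $\mathcal H(0)\to0$, the map $(X_*)^{-1}\mathcal H$ is a contraction of a fixed small closed ball for $\|\cdot\|_\gamma$. Its fixed point satisfies $\|h_n\|_\gamma\lesssim\|\mathcal H(0)\|_\gamma\to0$. This proves Theorem 1.6. ∎
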